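\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title[Whitney extension of divergence-free fields]{A Whitney extension theorem for divergence-free vector fields by flux equilibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Whitney's extension problem for $C^{m,\alpha}(\R^n)$ is well understood when the extension is unconstrained or constrained point-wise. We consider extensions that are required to be divergence-free or, more generally, closed differential forms. We prove that Taylor data on an arbitrary set have such an extension if and only if they satisfy Whitney's condition and a flux condition on the simplicial cycles with vertices in the set. A criterion of the same kind holds for point values when $m\le1$. The other two main features of the unconstrained theory are lost. For every $m$ and $\alpha$ there is no finiteness principle, and there is a compact set without a bounded linear extension operator. We determine the loss for divergence-free fields: for Taylor data at $N$ points, the best linear extension operator has norm of exact order $\log N$ in the worst case. We also show that every linear, exactly divergence-free recovery from grid values loses a logarithm in the maximum norm.
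\end{abstract}

\keywords{Whitney extension problem, divergence-free vector fields, closed differential forms, finiteness principle, linear extension operators, oblivious routing.}

\maketitle

\section{Introduction}
\label{sec:intro}

Prescribe on an arbitrary set $E\subset\R^n$ the values, or the Taylor polynomials, of an unknown function of class $C^{m,\alpha}$. \emph{Whitney's extension problem} \cite{Whitney,FeffermanSurvey} consists of three questions about such data. Which data have an extension? Is it enough to inspect subsets of $E$ of bounded cardinality, a property known as the \emph{finiteness principle}? Can an extension of nearly minimal norm be produced by a linear operator? For finite $E$ these are the basic questions about interpolating scattered data with optimal smoothness.

Without constraints all three questions have been answered, the last two affirmatively. For Taylor data this goes back to Whitney \cite{Whitney} and Glaeser \cite{Glaeser}. For point values it is due to Brudnyi and Shvartsman when $m=1$ \cite{BS97,BS01}, and to Fefferman for all $m$ \cite{Fefferman05,Fefferman09}. The finiteness principle also survives linear or convex constraints on the values of a vector field at each point \cite{FL,FIL}.

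Velocity fields of incompressible flows and magnetic fields, however, satisfy a differential constraint. Divergence-free fields and closed forms can be extended from Lipschitz domains by linear operators, up to topological obstructions. This was shown in \cite{KMPT}, and in \cite{GS} for spaces based on $L^1$ and $L^\infty$; see also \cite{Licht}. For fields that are merely continuous, extension from compact sets was studied in \cite{SH}. Closest to our setting is a theorem of Schiffer \cite{Schiffer}. It extends the restriction of a smooth closed form from a closed set, with an $L^\infty$ bound that is governed by the integrals of the form over simplices with vertices in the set. For finite sets, divergence-free kernel interpolation \cite{NW} gives extensions that are optimal in a Hilbert space norm. None of these results covers $C^{m,\alpha}$ data on an arbitrary set. Closed one-forms can be characterized by applying Whitney's theorem to a potential. Apart from this, the three questions have to our knowledge been open for divergence-free fields and closed forms.

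In this paper we answer them. We characterize the Taylor data that have a closed extension, for every set, form degree and order of smoothness (Theorem~\ref{thm:main}). For point values we obtain a similar criterion when $m\le 1$; for larger $m$ we only reduce the problem on finite sets to a linear program. The second and third questions have negative answers for both kinds of data and for all $m$ and $\alpha$ (Theorem~\ref{thm:finiteness} and Corollary~\ref{cor:linear}). For divergence-free Taylor data at $N$ points we construct a linear extension operator of norm $O(\log N)$ (Theorem~\ref{thm:linear}), and we show that this order is optimal.

Our extension formula is a version of the \v{C}ech--de Rham collating formula \cite[\S9]{BT}. Its term of top degree is the one used in \cite{Schiffer}, and the idea of adding correctors to it or to a classical extension appears for Sobolev spaces in \cite{GS}. In contrast to these works, we are not given the integrals of the form over simplices and have to choose them. The linear operator removes the divergence of Whitney's extension by solving local problems on overlapping patches. This technique is used for equilibrated error estimators \cite{BraessSchoberl}, for divergence-free reconstructions in finite element methods \cite{LLMS,LR}, and for the divergence equation on John domains \cite{DRS}. Here the local problems become solvable only after mass has been exchanged between patches, which we do with R\"acke's oblivious routing \cite{Racke}. Our lower bound is a counterpart of the lower bound for routing on grids \cite{BL}, but we prove it directly.

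The paper has four further sections. Section~\ref{sec:problem} states the problem and collects two tools. Section~\ref{sec:extension} contains the characterization and the linear operator. The negative results are proved in Section~\ref{sec:counter}, and Section~\ref{sec:conclusions} concludes.

\section{The extension problem for closed forms}
\label{sec:problem}

We define the trace seminorms, introduce the two quantities that will characterize them, and recall the Whitney covering.

\subsection{The extension problem}

Fix integers $n\ge2$, $1\le k\le n-1$ and $m\ge0$, fix $0<\alpha\le1$, and put $s:=m+\alpha$. We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $n$, $m$ and $\alpha$, and $a\approx b$ if $a\lesssim b\lesssim a$. The size $|\cdot|$ of a form at a point is the largest modulus of its coefficients.

Let $\mathcal Z$ be the space of closed $k$-forms on $\R^n$ with $C^m$ coefficients for which
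\[
|F|_s:=\max_{|\gamma|=m}\ \sup_{x\ne y}\frac{|\partial^\gamma F(x)-\partial^\gamma F(y)|}{|x-y|^\alpha}<\infty .
\]
For $m=0$, closedness is meant in the sense of distributions. When $k=n-1$ we identify forms with vector fields. Then $\mathcal Z$ consists of divergence-free fields, and the integral of a form is a flux.

The Taylor polynomial $J_xF$ of degree $m$ of $F\in\mathcal Z$ is closed. \emph{Taylor data} on a nonempty set $E$ are therefore families $P=(P_x)_{x\in E}$ of closed $k$-forms with polynomial coefficients of degree at most $m$. \emph{Value data} are maps $f$ from $E$ to the constant $k$-forms. Their trace seminorms are
\begin{align*}
\|P\|&:=\inf\{|F|_s\ :\ F\in\mathcal Z,\ J_xF=P_x\ \ \forall x\in E\},\\
\|f\|&:=\inf\{|F|_s\ :\ F\in\mathcal Z,\ F(x)=f(x)\ \ \forall x\in E\},
\end{align*}
with $\inf\emptyset=\infty$. For $m=0$ the two kinds of data coincide. A \emph{linear extension operator of norm at most $A$} is a linear map $T$ that assigns to all data $P$ with $\|P\|<\infty$ an extension $TP\in\mathcal Z$ with $|TP|_s\le A\|P\|$. The definition for value data is the same.

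\subsection{Two necessary conditions}

Whitney's condition is the finiteness of
\[
M_0(P):=\max_{|\gamma|\le m}\ \sup_{x\ne y\in E}\frac{|\partial^\gamma(P_x-P_y)(x)|}{|x-y|^{s-|\gamma|}}.
\]
Taylor's theorem gives $M_0(P)\lesssim\|P\|$. Expanding $P_x-P_y$ about $x$ we find, for $x,y\in E$, $z\in\R^n$ and $|\gamma|\le m$,
\begin{equation}
\label{eq:whitney}
|\partial^\gamma(P_x-P_y)(z)|\lesssim M_0(P)\,(|z-x|+|z-y|)^{s-|\gamma|}.
\end{equation}

A \emph{$k$-simplex in $E$} is a tuple $\sigma=(y_0,\dots,y_k)\in E^{k+1}$, with repetitions allowed, regarded as an affine singular simplex in $\R^n$. We denote its diameter by $|\sigma|$. A \emph{cycle} is a finite real combination $\sum_\sigma a_\sigma\sigma$ of $k$-simplices in $E$ with zero boundary. We set
\[
\Phi_P(\sigma):=\int_\sigma P_{y_0},
\]
and let $M_1(P)$ be the least $M\in[0,\infty]$ for which the \emph{flux condition}
\begin{equation}
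\label{eq:flux}
\Big|\sum_\sigma a_\sigma\Phi_P(\sigma)\Big|\le M\sum_\sigma|a_\sigma|\,|\sigma|^{s+k}
\end{equation}
holds for all cycles. If $F\in\mathcal Z$ extends $P$, then $\sum_\sigma a_\sigma\int_\sigma F=0$ by mollification and Stokes' theorem, while $|\int_\sigma(F-P_{y_0})|\lesssim|F|_s|\sigma|^{s+k}$. Hence
\begin{equation}
\label{eq:necessary}
M_0(P)+M_1(P)\lesssim\|P\|.
\end{equation}

\subsection{The Whitney covering}
\label{ss:covering}

Let $E$ be finite, $\Omega:=\R^n\setminus E$ and $\delta(x):=\dist(x,E)$. We recall the following from \cite[Chapter VI, \S1]{Stein}. The set $\Omega$ is tiled by closed dyadic cubes $Q_i$, of side $\ell_i$, with
\[
\diam Q_i\le\dist(Q_i,E)\le4\diam Q_i.
\]
We write $i\sim j$ if $i\ne j$ and the cubes touch. Each cube has boundedly many neighbours, and $\ell_i\approx\ell_j$ if $i\sim j$. Let $Q_i^*$ be the open concentric cube of side $\frac98\ell_i$. Then $\delta\approx\ell_i$ on $Q_i^*$, and $Q_i^*$ meets $Q_j^*$ exactly when $i=j$ or $i\sim j$. There is a partition of unity $\varphi_i\in C_c^\infty(Q_i^*)$ on $\Omega$ with $|\partial^\gamma\varphi_i|\le C_\gamma\ell_i^{-|\gamma|}$. For each $i$ we fix a point $x_i\in E$ nearest to $Q_i$.

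\begin{lemma}[Gluing]
\label{lem:glue}
Let $E$ be finite and $M_0(P)\le M$. Let $F$ be a smooth closed $k$-form on $\Omega$ such that
\begin{equation}
\label{eq:close}
|\partial^\gamma(F-P_y)(x)|\le M\delta(x)^{s-|\gamma|}\qquad\text{for }|\gamma|\le m+1,
\end{equation}
whenever $x\in\Omega$ and $y\in E$ is nearest to $x$. Then $F$ extends to an element of $\mathcal Z$ with $J_yF=P_y$ on $E$ and $|F|_s\lesssim M$.
\end{lemma}

\begin{proof}
By \eqref{eq:close}, the derivatives of $F-P_y$ up to order $m$ tend to zero at $y\in E$. So $F$ extends to a $C^m$ form with $J_yF=P_y$. It is closed on $\R^n$, because it is locally bounded and a cut-off at distance $\epsilon$ from $E$ has a gradient of $L^1$-norm $O(\epsilon^{n-1})$.

Let $|\gamma|=m$ and $x\ne x'$. If $|x-x'|\le\delta(x)/2$, the derivatives of order $m+1$ of $F$ are $O(M\delta(x)^{\alpha-1})$ on the segment $[x,x']$. Otherwise let $y\in E$ be nearest to $x$. By \eqref{eq:whitney} and \eqref{eq:close}, both $\partial^\gamma F(x)$ and $\partial^\gamma F(x')$ differ from the constant $\partial^\gamma P_y$ by $O(M|x-x'|^\alpha)$. In both cases $|\partial^\gamma F(x)-\partial^\gamma F(x')|\lesssim M|x-x'|^\alpha$.
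\end{proof}

\begin{lemma}[The local problem]
\label{lem:local}
For an open cube $Q$ of side $\ell$ there is a linear map $\mathcal B_Q$ from the functions $h\in C_c^\infty(Q)$ with $\int h=0$ to $C_c^\infty(Q;\R^n)$ such that $\dv\mathcal B_Qh=h$ and
\[
\max_{|\gamma|\le m+1}\ell^{|\gamma|}\|\partial^\gamma\mathcal B_Qh\|_\infty\lesssim\ell\max_{|\gamma|\le m+1}\ell^{|\gamma|}\|\partial^\gamma h\|_\infty .
\]
\end{lemma}

\begin{proof}
By scaling let $Q=(0,1)^n$. Fix $\psi\in C_c^\infty(0,1)$ with integral one and put
\[
h_a(x):=\psi(x_1)\cdots\psi(x_a)\int h(t_1,\dots,t_a,x_{a+1},\dots,x_n)\,\dd t_1\cdots\dd t_a,
\]
so that $h_0=h$ and $h_n=0$. The function $h_{a-1}-h_a$ has zero integral in $x_a$. Take its compactly supported primitive in $x_a$ as the $a$th component of $\mathcal B_Qh$.
\end{proof}

\section{Divergence-free extension}
\label{sec:extension}

We first show that the two necessary conditions are sufficient. The extension obtained in this way relies on the Hahn--Banach theorem and is not linear in the data. We then construct a linear one.

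\subsection{A characterization of the traces}

\begin{theorem}[Whitney extension theorem for closed forms]
\label{thm:main}
For every nonempty set $E\subset\R^n$ and all Taylor data $P$ on $E$,
\[
\|P\|\approx M_0(P)+M_1(P).
\]
In particular, $P$ has an extension in $\mathcal Z$ if and only if $M_0(P)$ and $M_1(P)$ are finite.
\end{theorem}

\begin{proof}
In view of \eqref{eq:necessary} we assume $M:=M_0(P)+M_1(P)<\infty$ and construct an extension. In Steps 1--4 the set $E$ is finite.

\emph{Step 1: choice of the fluxes.} On cycles, $\Phi_P$ is dominated by the seminorm on the right of \eqref{eq:flux}. By the Hahn--Banach theorem there is a linear functional $\eta$ on all $k$-chains that equals $\Phi_P$ on cycles and satisfies $|\eta(\sigma)|\le M|\sigma|^{s+k}$. Then $c:=\Phi_P-\eta$ satisfies
\begin{equation}
\label{eq:cocycle}
c(\partial\tau)=0,\qquad|c(\sigma)-\Phi_P(\sigma)|\le M|\sigma|^{s+k}
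\end{equation}
for all $(k+1)$-simplices $\tau$ and all $k$-simplices $\sigma$ in $E$.

\emph{Step 2: a closed form on $\Omega$.} For a $p$-form $\omega$ with $p\ge1$ and $y\in\R^n$, let
\[
\mathcal K_y\omega(x):=\int_0^1t^{p-1}\,\iota_{x-y}\,\omega(y+t(x-y))\,\dd t
\]
be the Poincar\'e operator. It satisfies $\int_\tau\mathcal K_y\omega=\int_{(y,\tau)}\omega$ for every affine $(p-1)$-simplex $\tau$. For a tuple of indices $I=(i_0,\dots,i_j)$ put
\[
x_I:=(x_{i_0},\dots,x_{i_j}),\quad
H_I:=\mathcal K_{x_{i_j}}\cdots\mathcal K_{x_{i_0}},\quad
\theta_I:=\varphi_{i_0}\,\dd\varphi_{i_1}\wedge\dots\wedge\dd\varphi_{i_j},
\]
and let $H_\emptyset$ be the identity. Thus $\int_\tau H_I\omega=\int_{(x_I,\tau)}\omega$. We write $\sum_{I}^{(j)}$ for the locally finite sum over all tuples $(i_0,\dots,i_j)$, and $I\setminus a$ for $I$ with the entry $i_a$ removed. Define on $\Omega$
\begin{equation}
\label{eq:formula}
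F:=\sum_{j=0}^{k-1}(-1)^j\,\dd\Big(\sum\nolimits_I^{(j)}\theta_I\wedge H_IP_{x_{i_0}}\Big)+\sum\nolimits_I^{(k)}c(x_I)\,\theta_I .
\end{equation}
Since $\sum_l\varphi_l=1$, and since $c(\partial(x_l,x_I))=0$,
\[
\dd F=\sum_l\sum\nolimits_I^{(k)}\sum_{a=0}^k(-1)^a\,c(x_l,x_{I\setminus a})\,\varphi_l\,\dd\varphi_{i_0}\wedge\dots\wedge\dd\varphi_{i_k}.
\]
The coefficient of the $a$th term does not depend on $i_a$, and $\sum_i\dd\varphi_i=0$. Hence $\dd F=0$.

\emph{Step 3: reproduction of closed forms.} Let $\omega$ be a smooth closed $k$-form on $\R^n$. We claim that \eqref{eq:formula} returns $\omega$ if every $P_{x_{i_0}}$ is replaced by $\omega$ and $c(\sigma)$ by $\int_\sigma\omega$. Let $I=(i_0,\dots,i_j)$. Stokes' theorem on the $(k+1)$-simplices $(x_I,\tau)$, with $\tau$ arbitrary, gives
\begin{equation}
\label{eq:zigzag}
\sum_{a=0}^j(-1)^aH_{I\setminus a}\,\omega=
\begin{cases}
(-1)^j\,\dd H_I\omega,&0\le j\le k-1,\\[2pt]
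(-1)^k\int_{x_I}\omega,&j=k.
\end{cases}
\end{equation}
Put $Y_{-1}:=\omega$ and $Y_j:=\sum_I^{(j)}\dd\theta_I\wedge H_I\omega$ for $0\le j\le k-1$. Multiply the left side of \eqref{eq:zigzag} by $\theta_I$ and sum over $I$. The terms with $a\ge1$ vanish because $\sum_i\dd\varphi_i=0$, and the term with $a=0$ gives $Y_{j-1}$. Consequently, for $0\le j\le k-1$,
\[
\dd\Big(\sum\nolimits_I^{(j)}\theta_I\wedge H_I\omega\Big)=Y_j+Y_{j-1},
\qquad
\sum\nolimits_I^{(k)}\theta_I\int_{x_I}\omega=(-1)^kY_{k-1}.
\]
The sum in \eqref{eq:formula} telescopes to $Y_{-1}=\omega$, as claimed.

\emph{Step 4: the estimate.} Let $x\in\Omega$ and $r:=\delta(x)$, and let $y\in E$ be nearest to $x$. By Step 3, $F-P_y$ is given by \eqref{eq:formula} with $P_{x_{i_0}}-P_y$ in place of $P_{x_{i_0}}$ and $c(\sigma)-\int_\sigma P_y$ in place of $c(\sigma)$. Boundedly many indices contribute near $x$, and their points $x_i$ lie in a ball about $x$ of radius comparable to $r$. On this ball $|P_{x_{i_0}}-P_y|\lesssim Mr^s$ by \eqref{eq:whitney}. So $H_I(P_{x_{i_0}}-P_y)$ is a polynomial form of degree at most $m+k$ and of size $O(Mr^{s+j+1})$ on the ball. Its derivatives of order $\nu$ are therefore $O(Mr^{s+j+1-\nu})$. Moreover, \eqref{eq:cocycle} and \eqref{eq:whitney} give
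\[
\Big|c(x_I)-\int_{x_I}P_y\Big|\lesssim Mr^{s+k}.
\]
The derivatives of order $\nu$ of $\theta_I$ are $O(r^{-j-\nu})$. Leibniz' rule now yields \eqref{eq:close} with $CM$ in place of $M$, and Lemma~\ref{lem:glue} completes the proof for finite $E$.

\emph{Step 5: arbitrary sets.} Choose finite sets $E_1\subset E_2\subset\dots\subset E$ whose union is dense in $E$. Restricting the data does not increase $M_0$ or $M_1$, so there are extensions $F_j$ from $E_j$ with $|F_j|_s\lesssim M$. They have a common Taylor polynomial at a point of $E_1$. By the Arzel\`a--Ascoli theorem a subsequence converges locally in $C^m$ to some $F\in\mathcal Z$ with $|F|_s\lesssim M$. We have $J_xF=P_x$ on $\bigcup_jE_j$, and both sides are continuous in $x\in E$.
\end{proof}

For value data $f$, let $M_0(f)$ be the infimum of $M_0(P)$ over all Taylor data with $P_x(x)=f(x)$. For $m=0$ this is the H\"older constant of $f$. Let $M_1(f)$ be the least constant in \eqref{eq:flux} when $\Phi_P(\sigma)$ is replaced by
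\[
\Phi_f(\sigma):=\int_\sigma\frac{f(y_0)+\dots+f(y_k)}{k+1}.
\]

\begin{corollary}[Point values]
\label{cor:values}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $m\le1$, then $\|f\|\approx M_0(f)+M_1(f)$ for every set $E$.
\item For every $m$ and every set $E$ of $N$ points, $\|f\|$ is comparable to the value of a linear program with $O(N^{k+2})$ unknowns and constraints.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $\|f\|=\inf\|P\|$, the infimum being taken over all $P$ with $P_x(x)=f(x)$. If $m\le1$, then $P_{y_0}$ is affine, so its mean over $\sigma$ is the mean of its values at the vertices. Hence $|\Phi_P(\sigma)-\Phi_f(\sigma)|\lesssim M_0(P)|\sigma|^{s+k}$, and therefore $M_0(P)+M_1(P)\approx M_0(P)+M_1(f)$. Now (i) follows from Theorem~\ref{thm:main}.

For (ii), minimize $M$ over $(M,P,c)$ subject to $P_x(x)=f(x)$, $M_0(P)\le M$ and \eqref{eq:cocycle}. These constraints are linear. The value is comparable to $\|f\|$ by \eqref{eq:necessary} and Steps 1--4 above.
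\end{proof}

\begin{remark}
For example, a Lipschitz field $f\colon E\to\R^3$ on a set $E\subset\R^3$ has a divergence-free Lipschitz extension if and only if, for some $M$, the trapezoidal rule for its flux through every $2$-cycle $\sum a_\sigma\sigma$ in $E$ is at most $M\sum|a_\sigma||\sigma|^3$ in modulus.
\end{remark}

\subsection{A linear extension operator}
\label{ss:linear}

In the rest of this section $k=n-1$, the set $E$ has $N\ge2$ points, and $\kappa:=s+n-1$. A \emph{flow} is a family of real numbers $u_{ij}=-u_{ji}$, indexed by the pairs $i\sim j$. We set
\[
(\dv u)_i:=\sum_{j\sim i}u_{ij},\qquad
\|u\|:=\sup_{i\sim j}\frac{|u_{ij}|}{w_{ij}},\qquad
w_{ij}:=(\ell_i+\ell_j)^\kappa,
\]
and call $w_{ij}$ the capacity of the edge $i\sim j$. The extension operator uses one auxiliary operator. We state its properties now and verify in Section~\ref{ss:routing} that it always exists.

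\begin{assumption}[Properties of a routing operator]
\label{as:routing}
There is a linear map $\mathcal R$ from $\{\dv u:\|u\|<\infty\}$ to the flows such that
\begin{enumerate}[label=(\roman*)]
\item $\dv\mathcal R\beta=\beta$ for all $\beta$ in its domain;
\item $\|\mathcal R\dv u\|\lesssim\log N\,\|u\|$ for all flows $u$ with $\|u\|<\infty$.
\end{enumerate}
\end{assumption}

\begin{theorem}[Linear extension]
\label{thm:linear}
For every set $E\subset\R^n$ of $N\ge2$ points there is a linear extension operator $T$ for divergence-free Taylor data with
\[
|TP|_s\lesssim\log N\,\|P\|.
\]
\end{theorem}

\begin{proof}
Let $U:=\sum_i\varphi_iP_{x_i}$ be Whitney's extension on $\Omega$. Put $g:=\dv U$ and $\beta_i:=\int\varphi_ig$. If $y\in E$ is nearest to $x$, then $U-P_y=\sum_i\varphi_i(P_{x_i}-P_y)$ and $\dv P_y=0$. So \eqref{eq:whitney} gives, for $|\gamma|\le m+1$,
\begin{equation}
\label{eq:Ug}
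\begin{aligned}
|\partial^\gamma(U-P_y)(x)|&\lesssim M_0(P)\,\delta(x)^{s-|\gamma|},\\
|\partial^\gamma g(x)|&\lesssim M_0(P)\,\delta(x)^{s-1-|\gamma|}.
\end{aligned}
\end{equation}

We first show that $\beta$ lies in the domain of $\mathcal R$. Since $E$ is finite, $M_0(P)$ and $M_1(P)$ are finite, so $P$ has an extension $F\in\mathcal Z$. For any such $F$, the field $G:=U-F$ satisfies $\dv G=g$ and $|G|\lesssim|F|_s\delta^s$ on $\Omega$. The flow
\[
u^F_{ij}:=\int G\cdot(\varphi_i\nabla\varphi_j-\varphi_j\nabla\varphi_i)
\]
therefore has $\|u^F\|\lesssim|F|_s$ and $(\dv u^F)_i=-\int G\cdot\nabla\varphi_i=\beta_i$. It follows that $u:=\mathcal R\beta$ is defined and is linear in $P$. Taking the infimum over $F$ in Assumption~\ref{as:routing}(ii), we find
\begin{equation}
\label{eq:u}
\dv u=\beta,\qquad\|u\|\lesssim\log N\,\|P\|.
\end{equation}

We next set up the local problems. For $i\sim j$ the set $Q_i^*\cap Q_j^*$ contains a ball of radius comparable to $\ell_i$. Fix $\rho_{ij}=\rho_{ji}\in C_c^\infty(Q_i^*\cap Q_j^*)$ with integral one and $|\partial^\gamma\rho_{ij}|\lesssim\ell_i^{-n-|\gamma|}$ for $|\gamma|\le m+1$. The functions
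\[
h_i:=\varphi_ig-\sum_{j\sim i}u_{ij}\rho_{ij}\in C_c^\infty(Q_i^*)
\]
have integral zero by \eqref{eq:u}, and $\sum_ih_i=g$ because $u$ is antisymmetric. Hence
\[
TP:=U-\sum_i\mathcal B_{Q_i^*}h_i
\]
is divergence-free on $\Omega$ and linear in $P$. By \eqref{eq:necessary}, \eqref{eq:Ug} and \eqref{eq:u},
\[
|\partial^\gamma h_i|\lesssim\log N\,\|P\|\,\ell_i^{s-1-|\gamma|}\qquad\text{for }|\gamma|\le m+1 .
\]
Lemma~\ref{lem:local} and \eqref{eq:Ug} now show that $TP$ satisfies \eqref{eq:close} with $M=C\log N\,\|P\|$. The result follows from Lemma~\ref{lem:glue}.
\end{proof}

\subsection{A routing operator}
\label{ss:routing}

The graph of Whitney cubes is infinite, and the number of scales that $E$ spans is not bounded in terms of $N$. We therefore first contract this graph to one with $O(N^2)$ vertices.

\subsubsection{Routing away from clusters}

Fix a large constant $\lambda$ and then a much larger constant $\Lambda$, both depending only on $n$. Call an index $i$ \emph{essential} if
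\[
\ell_i/\Lambda\le|y-x_i|\le\Lambda\ell_i\qquad\text{for some }y\in E.
\]
For a given pair $(x_i,y)$ there are boundedly many possible sides and positions of $Q_i$. So there are $O(N^2)$ essential indices.

Let $i$ be inessential. Then the cluster $\mathcal C_i:=\{y\in E:|y-x_i|\le\Lambda\ell_i\}$ lies within distance $\ell_i/\Lambda$ of $x_i$. Let $z_i$ be the centre of $Q_i$ and consider the segment of points $x_i+t(z_i-x_i)$, $1\le t\le\lambda$. If $\Lambda\ge20\sqrt n\,\lambda$, then $t\ell_i/2\le\delta\le5\sqrt n\,t\ell_i$ at these points. Let the \emph{parent} $p(i)$ be the index of a cube that contains the far end of the segment. Its side is comparable to $\lambda\ell_i$, with constants independent of $\lambda$ and $\Lambda$. We may therefore choose $\lambda$ and $\Lambda$ so that
\begin{equation}
\label{eq:parent}
2\ell_i\le\ell_{p(i)}\le\Lambda\ell_i,\qquad x_{p(i)}\in\mathcal C_i.
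\end{equation}
The cubes that meet the segment contain a path $\pi_i$ from $i$ to $p(i)$. It consists of boundedly many cubes, all of side comparable to $\ell_i$. Each edge thus lies on boundedly many paths $\pi_i$.

Essential indices have no parent. We write $j\preceq i$ if $i$ is reached from $j$ by taking the parent zero or more times.

\begin{lemma}[Routing along the forest]
\label{lem:forest}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For every $i$ we have $\sum_{j\preceq i}\ell_j^\kappa\lesssim\ell_i^\kappa$.
\item There is a linear map $\mathcal S$ with the following property. If $|b_i|\le M\ell_i^\kappa$ for all $i$, and $\sum_{j\preceq a}b_j=0$ for all essential $a$, then $\dv\mathcal Sb=b$ and $\|\mathcal Sb\|\lesssim M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $j$ and $p(j)$ are both inessential. By \eqref{eq:parent}, every point of $\mathcal C_{p(j)}$ is within distance $(\ell_{p(j)}+\ell_j)/\Lambda\le\Lambda\ell_j$ of $x_j$. So $\mathcal C_{p(j)}\subset\mathcal C_j$. Together with \eqref{eq:parent} this gives $x_i\in\mathcal C_j$ whenever $j\preceq i$ and $j\ne i$. Hence $\dist(Q_j,x_i)\lesssim\ell_j$ for all $j\preceq i$. There are boundedly many such cubes of each dyadic side, and their sides are at most $\ell_i$. Summing a geometric series proves (i).

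For (ii), put $\hat b_i:=\sum_{j\preceq i}b_j$, so that $|\hat b_i|\lesssim M\ell_i^\kappa$ by (i). Let $\mathcal Sb$ be the sum, over all inessential $i$, of $\hat b_i$ times the unit flow along $\pi_i$. Then $\|\mathcal Sb\|\lesssim M$. Since $\hat b_i=0$ for essential $i$, we have for every $i$
\[
(\dv\mathcal Sb)_i=\hat b_i-\sum_{j\,:\,p(j)=i}\hat b_j=b_i.\qedhere
\]
\end{proof}

\subsubsection{Definition and analysis of the routing operator}

We use the following theorem of R\"acke \cite{Racke}. Let $\mathcal G$ be a connected graph with $\nu\ge2$ vertices and positive edge capacities. A \emph{decomposition tree} is a tree whose leaves are the vertices of $\mathcal G$, together with a map that sends each node to a vertex of $\mathcal G$ (each leaf to itself) and each tree edge to a path in $\mathcal G$ between the images of its ends. Each tree edge induces a cut of $\mathcal G$, and it loads its path with the capacity of this cut. The theorem states that, for some convex combination of decomposition trees, the total load of every edge of $\mathcal G$ is at most $C\log\nu$ times its capacity, with $C$ absolute.

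Demands with sum zero are met by a unique flow in each tree. Mapping these flows to $\mathcal G$ and taking the convex combination defines a linear right inverse $\mathcal R_{\mathcal G}$ of the divergence on $\mathcal G$. If the demands are $\dv v$, the flow on a tree edge equals the net flow of $v$ across the induced cut. So, in the norm defined by the capacities,
\begin{equation}
\label{eq:racke}
\|\mathcal R_{\mathcal G}\dv v\|\le C\log\nu\,\|v\|.
\end{equation}

\begin{lemma}
\label{lem:routing}
For every set $E$ of $N\ge2$ points there is an operator $\mathcal R$ with the properties in Assumption~\ref{as:routing}.
\end{lemma}

\begin{proof}
Let $r(i)$ be the essential index $a$ with $i\preceq a$, or $r(i):=\infty$ if there is none. The vertices of $\mathcal G$ are the essential indices and $\infty$. Two distinct vertices $a,a'$ are joined with capacity
\[
\hat w_{aa'}:=\sum\{w_{ij}\ :\ i\sim j,\ r(i)=a,\ r(j)=a'\}
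\]
whenever this is nonzero. One of $a,a'$ is essential, so the sum converges by Lemma~\ref{lem:forest}(i). The graph is connected, because $\Omega$ is connected and all sufficiently large cubes have $r(i)=\infty$. It has $O(N^2)$ vertices.

Summing a flow $u$ with $\|u\|<\infty$ over the same sets of edges gives a flow $\hat u$ on $\mathcal G$ with $\|\hat u\|\le\|u\|$. For essential $a$ the edges within $\{i\preceq a\}$ cancel in an absolutely convergent sum, so
\begin{equation}
\label{eq:push}
(\dv\hat u)_a=\sum_{i\preceq a}(\dv u)_i.
\end{equation}
The entries of $\dv\hat u$ sum to zero. Hence $\dv\hat u$ depends only on $\beta:=\dv u$, and it does so linearly.

Let $v:=\mathcal R_{\mathcal G}\dv\hat u$, and lift $v$ by setting
\[
u'_{ij}:=v_{aa'}\,w_{ij}/\hat w_{aa'}\quad\text{if }r(i)=a\ne a'=r(j),
\]
and $u'_{ij}:=0$ if $r(i)=r(j)$. Then $\widehat{u'}=v$, and $\|u'\|\lesssim\log N\,\|u\|$ by \eqref{eq:racke}. The remainder $b:=\beta-\dv u'$ satisfies $|b_i|\lesssim\log N\,\|u\|\,\ell_i^\kappa$. Applying \eqref{eq:push} to $u$ and to $u'$ shows that $\sum_{i\preceq a}b_i=0$ for every essential $a$. By Lemma~\ref{lem:forest}(ii), $\mathcal R\beta:=u'+\mathcal Sb$ has both required properties.
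\end{proof}

\section{Counterexamples}
\label{sec:counter}

We now show that the flux condition cannot be tested on small subsets and that the logarithm in Theorem~\ref{thm:linear} is necessary. We give the constructions for $k=n-1$. For smaller $k$, carry them out in $\R^{k+1}\subset\R^n$. Pulling back by the projection onto $\R^{k+1}$ and by the inclusion preserves closedness, commutes with taking data on $E\subset\R^{k+1}$, and does not increase $|\cdot|_s$. This transfers Theorem~\ref{thm:finiteness} and Corollary~\ref{cor:linear}(ii) to all $k$.

We use the following standard fact. If $L\ge m+1$ and a $C^m$ function $V$ vanishes on the grid $\{0,\dots,L\}^\nu$, with $\nu\le n$, then
\begin{equation}
\label{eq:grid}
|V|\lesssim|V|_s\quad\text{on }[0,L]^\nu .
\end{equation}
Indeed, every point of the box lies in a grid cube of side $m+1$. The Taylor polynomial of $V$ at this point is $O(|V|_s)$ at the nodes of that cube, and these nodes determine polynomials of degree $m$.

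\subsection{Failure of the finiteness principle}

\begin{theorem}
\label{thm:finiteness}
For every $N_0$ and $A$ there are Taylor data, and also value data, on a finite set whose restrictions to all subsets of at most $N_0$ points have trace seminorm at most $1$, while the trace seminorm of the full data exceeds $A$.
\end{theorem}

\begin{proof}
Let $Q:=(-1,1)^n$ and $E:=L^{-1}\Z^n\cap\partial Q$. Let $\zeta$ be a smooth radial function that vanishes for $|x|\le\frac14$ and equals one for $|x|\ge\frac12$. We take the data of $F_0(x):=\zeta(x)\,x/|x|^n$, which is divergence-free near $\partial Q$.

Given at most $N_0$ points of $E$, there is a cap of the unit sphere that avoids their directions and has a radius depending only on $N_0$ and $n$. Subtracting from $1$ a bump supported in this cap, we obtain a smooth function $\theta$ on the sphere that has mean zero, equals one near these directions, and has derivatives bounded in terms of $N_0$. Put $F_1(x):=\theta(x/|x|)F_0(x)$. Then $\dv F_1$ is supported in $\{|x|\le\frac12\}$ and has integral zero. So $F_1-\mathcal B_Q\dv F_1$ is divergence-free, equals $F_0$ near the given points, and has seminorm at most a constant $C(N_0)$ that is independent of $L$.

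On the other hand, let $F\in\mathcal Z$ equal $F_0$ on $E$. Applying \eqref{eq:grid} on each face of $Q$, after scaling, gives $|F-F_0|\lesssim(|F|_s+1)L^{-s}$ on $\partial Q$. The flux of $F$ through $\partial Q$ is zero, and that of $F_0$ is the area of the unit sphere. Hence $|F|_s+1\gtrsim L^s$. Divide the data by $C(N_0)$ and take $L$ large.
\end{proof}

\subsection{A lower bound for linear methods}

Write $J_EF:=(J_xF)_{x\in E}$. The map $\mathcal I$ in the next theorem need not interpolate. The theorem also covers maps that use point values only, since these depend linearly on $J_EF$.

\begin{theorem}
\label{thm:lower}
Let $L\ge m+2$ and $E\cap[-4L,4L]^n=\{0,\dots,L\}^n$. Let $\mathcal I$ be a linear map from $\{J_EF:F\in\mathcal Z\}$ to continuous divergence-free fields on $\R^n$ such that
\begin{equation}
\label{eq:recovery}
\sup_{[0,L]^n}|F-\mathcal IJ_EF|\le A|F|_s\qquad\forall F\in\mathcal Z.
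\end{equation}
Then $1+A\gtrsim\log L$.
\end{theorem}

\begin{proof}
We derive from $\mathcal I$ a linear right inverse of the lattice divergence and then test it with a logarithm. Let $e_a$ be the unit vectors. For functions on $\Z^n$ let $\partial_aq(z):=q(z)-q(z-e_a)$. For $\xi\colon\Z^n\to\R^n$ let $D\xi:=\sum_a\partial_a\xi_a$. All such $\xi$ below are supported in $\{|z|_\infty\le3L\}$.

\emph{Step 1: fields whose data depend only on $D\xi$.} Fix $\rho\in C_c^\infty((\frac14,\frac34)^n)$ with integral one, and put
\[
b_a(x):=e_a\int_0^1\rho(x-te_a)\,\dd t,\qquad
G_\xi:=\sum_{z,a}\xi_a(z)\,b_a(\cdot-z).
\]
Since $n\ge2$, the field $G_\xi$ vanishes near $\Z^n$. It is supported in $(-4L,4L)^n$, so it vanishes near $E$. With $\beta:=D\xi$ we have $\dv G_\xi=\sum_z\beta(z)\rho(\cdot-z)$. Let $H_\beta$ be the gradient of the Newtonian potential of this function. It depends only on $\beta$, and $\dv H_\beta=\dv G_\xi$. Moreover,
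\[
H_\beta=\sum_{z,a}\xi_a(z)\Psi_a(\cdot-z),\qquad\Psi_a:=\nabla\Delta^{-1}\dv b_a .
\]
The fields $\Psi_a$ are smooth and satisfy $|\partial^\gamma\Psi_a(x)|\le C_\gamma(1+|x|)^{-n-|\gamma|}$. For $|\gamma|=m$ this implies
\begin{align*}
\sum_z|\partial^\gamma\Psi_a(x-z)-\partial^\gamma\Psi_a(y-z)|&\lesssim\min\{|x-y|,\log(2+|x-y|)\}\\
&\lesssim|x-y|^\alpha .
\end{align*}
Therefore $F_\xi:=H_\beta-G_\xi$ belongs to $\mathcal Z$, and
\[
|F_\xi|_s\lesssim\|\xi\|_\infty,\qquad J_EF_\xi=J_EH_\beta .
\]

\emph{Step 2: a right inverse of $D$.} The field
\[
V_\beta:=H_\beta-\mathcal IJ_EH_\beta=G_\xi+(F_\xi-\mathcal IJ_EF_\xi)
\]
is a linear function of $\beta$, and its divergence is $\sum_z\beta(z)\rho(\cdot-z)$. By \eqref{eq:recovery} it is $O((1+A)\|\xi\|_\infty)$ on $[0,L]^n$.

Let $X:=\{0,\dots,L-1\}^n$. If $z$ or $z+e_a$ lies in $X$, let $(S\beta)_a(z)$ be the flux of $V_\beta$ in the direction $e_a$ through the common face of the cells $z+[0,1]^n$ and $z+e_a+[0,1]^n$. Otherwise let $(S\beta)_a(z):=0$. Then $S$ is linear. By Gauss' theorem and the bound on $V_\beta$,
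\begin{equation}
\label{eq:S}
DS\beta=\beta\ \text{ on }X,\qquad\|SD\xi\|_\infty\lesssim(1+A)\|\xi\|_\infty .
\end{equation}

\emph{Step 3: the test function.} Let $q(z):=\max\{0,\log(L/(1+|z|))\}$. Then
\[
q(0)=\log L,\qquad\sum_zq(z)\lesssim L^n,\qquad|\partial_aq(z)|\lesssim(1+|z|)^{-1}.
\]
Given $a$, choose $a'\ne a$ and put $\psi(z):=z_{a'}q(z)$. The field
\[
\tau^a:=q\,e_a-(\partial_{a'}\psi\,e_a-\partial_a\psi\,e_{a'})
=-(z_{a'}-1)\,\partial_{a'}q\,e_a+z_{a'}\,\partial_aq\,e_{a'}
\]
is supported in $\{|z|_\infty\le L\}$. Its first form shows that $D\tau^a=\partial_aq$, and its second that $\|\tau^a\|_\infty\lesssim1$. Thus
\[
q(\cdot-x)-q(\cdot-x-e_a)=D\tau^a(\cdot-x).
\]
Summing along a lattice path shows that $v^x:=S\big(q(\cdot-x)-q\big)$ is defined for all $x\in\{-1,\dots,L-1\}^n$. For these $x$, and whenever $x-e_a$ is in the same range, \eqref{eq:S} gives
\begin{equation}
\label{eq:v}
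\|v^x-v^{x-e_a}\|_\infty\lesssim1+A,\qquad\|v^x\|_\infty\lesssim(1+A)L .
\end{equation}

We evaluate $\Sigma:=\sum_{x\in X}(Dv^x)(x)$ in two ways. By \eqref{eq:S}, $(Dv^x)(x)=q(0)-q(x)$, so
\[
\Sigma\ge L^n(\log L-C).
\]
By the definition of $D$, on the other hand,
\[
\Sigma=\sum_{a}\sum_{x\in X}\big(v^x_a(x)-v^{x-e_a}_a(x-e_a)\big)
+\sum_{a}\sum_{x\in X}\big(v^{x-e_a}_a-v^x_a\big)(x-e_a).
\]
The first sum telescopes to $O(L^{n-1})$ terms, each $O((1+A)L)$ by \eqref{eq:v}. The second has $O(L^n)$ terms, each $O(1+A)$. So $\Sigma\lesssim(1+A)L^n$, and comparing the two bounds gives the result.
\end{proof}

\begin{corollary}[Sharpness and non-existence]
\label{cor:linear}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For divergence-free Taylor data, the supremum over all sets of at most $N$ points of the least norm of a linear extension operator is of exact order $\log N$ as $N\to\infty$. The lower bound also holds for value data.
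\item There is a countable compact set that has no bounded linear extension operator, either for Taylor data or for value data.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $E$ be as in Theorem~\ref{thm:lower}, and let $T$ be a linear extension operator of norm $A$. The difference between $F\in\mathcal Z$ and the extension of its data vanishes on the grid and has seminorm at most $(1+A)|F|_s$. By \eqref{eq:grid}, the estimate \eqref{eq:recovery} holds with $C(1+A)$ in place of $A$. Hence $1+A\gtrsim\log L$. Taking $E=\{0,\dots,L\}^n$ and recalling Theorem~\ref{thm:linear} proves (i).

For (ii), let $L_j:=j+m+2$ and $0<\epsilon_j\le2^{-j}/(100L_j)$, and put
\[
E:=\{0\}\cup\bigcup_{j\ge1}\big(2^{-j}e_1+\epsilon_j\{0,\dots,L_j\}^n\big).
\]
For each $j$, a translation and a dilation bring $E$ into the position required in Theorem~\ref{thm:lower} with $L=L_j$. These do not change the norm of an extension operator. So $1+A\gtrsim\log L_j$ for all $j$, which is impossible.
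\end{proof}

\begin{remark}
Rescale Theorem~\ref{thm:lower} to the grid of mesh size $h=1/L$ in the unit cube. For small $h$, every linear and exactly divergence-free recovery from the grid values then has a maximum norm error of at least $c\,h^s\log(1/h)$ for some $F\in\mathcal Z$ with $|F|_s\le1$. This applies in particular to divergence-free kernel interpolation. By \eqref{eq:grid}, choosing a divergence-free extension of nearly minimal seminorm gives a nonlinear recovery with error $O(h^s)$.
\end{remark}

\section{Conclusions}
\label{sec:conclusions}

We characterized the Taylor data on an arbitrary set that extend to a divergence-free field, or to a closed form, of class $C^{m,\alpha}$. The only obstruction beyond Whitney's is a flux condition on cycles with vertices in the set. In contrast to the unconstrained problem, there is no finiteness principle and in general no bounded linear extension operator. For divergence-free Taylor data at $N$ points, linearity costs a factor of exact order $\log N$, and local problems on patches combined with oblivious routing attain this order. We have not found a criterion as explicit as Corollary~\ref{cor:values}(i) for point values with $m\ge2$. Nor have we proved a matching upper bound for linear operators on point values with $m\ge1$, or on forms of degree less than $n-1$.

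\end{document}
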